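\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}

\title{Szeg\"{o} kernels on singular varieties: equivariant asymptotics and the Arveson--Douglas conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
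\maketitle

\begin{abstract}
Let $M\subset\PP^N$ be a projective variety with arbitrary singularities, and let $A$ be the restriction to $M$ of the hyperplane bundle, with a positively curved metric. We prove that the Szeg\"{o} kernel of $A^{\otimes k}$ decays exponentially away from the diagonal at the scale $k^{-1/2}$, uniformly up to the singular locus. The same holds for the linear series defined by any coherent subsheaf of a trivial bundle. For $M=\PP^N$, the underlying estimate proves the Arveson--Douglas conjecture for all graded submodules. When a compact group acts with nowhere vanishing moment map, we show that the equivariant Szeg\"{o} kernels concentrate along the orbits. For $SU(2)$ we find their leading asymptotics at every point, singular or not.
\end{abstract}

\section{Introduction}

Let $M\subset\PP:=\PP^N$ be a reduced complex projective variety of pure dimension $d\ge1$. It may be reducible, and its singularities are arbitrary. Let $\widehat M\subset V:=\CC^{N+1}$ be the cone over $M$, and set $S:=\CC[z_0,\dots,z_N]$ and $R:=S/I(M)$.

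Fix a smooth Hermitian metric of positive curvature on $\mathcal O_\PP(1)$, and let $A$ be the restriction of this line bundle to $M$. The dual metric is a function $|z|_h$ on $V\setminus\{0\}$ such that $(\imath/2)\,\partial\dbar\log|z|_h^2$ descends to a K\"{a}hler form $\omega$ on $\PP$. The regular locus of $M$ carries the volume form $\dd V_M:=\omega^d/d!$. The unit circle bundle of $A^\vee$ is
$$X:=\{z\in\widehat M:\ |z|_h=1\}.$$
We write $m_x\in M$ for the image of $x\in X$, and give $X$ the circle invariant measure whose image is $\dd V_M$. Distances are extrinsic: Fubini--Study on $\PP$ (with diameter $\pi/2$), and Euclidean on $X$. The Hardy space $H(X)$ is the closure of $R$ in $L^2(X)$. Its $k$-th isotype for the circle action is $R_k$, which equals $H^0(M,A^{\otimes k})$ for large $k$. Let $\Pi_k(x,y)$ be the kernel of the orthogonal projector onto $R_k$.

Suppose that a compact connected Lie group $G$ acts unitarily on $V$, preserving $\widehat M$ and $h$. Then $G$ acts on $H(X)$ by $\mu(g)f:=f\circ g^{-1}$, and there is a moment map $\Phi:\PP\to\mathfrak g^\vee$, given by
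\begin{equation}\label{eqn:moment}
\langle\Phi([z]),\xi\rangle:=\imath\,\big(\partial\log|\cdot|_h^2\big)_z(\xi z).
\end{equation}
If $\Phi$ does not vanish on $M$, the isotype $H(X)_{\bnu}$ of highest weight $\bnu$ is finite dimensional, and one asks how its reproducing kernel $\Pi_{\bnu}$ behaves as $\bnu\to\infty$.

For smooth $M$, Galasso and Paoletti answered this question for $G=SU(2)$ in \cite{gp}. Tori and general compact groups are treated in \cite{p1} and \cite{p2} under transversality assumptions, and singular points of the moment map are studied in \cite{ga}. The method of \cite{gp}, like that of \cite{z} and \cite{sz}, rests on the parametrix of Boutet de Monvel and Sj\"{o}strand \cite{bs}, and so requires $X$ to be smooth. Yet the condition $0\notin\Phi(M)$ says that $\widehat M$ lies in the null cone of $V$. The basic examples are thus the components of null cones, and these are usually singular.

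On a singular variety there is no such parametrix. To my knowledge, even the first property one needs, namely that $\Pi_k$ concentrates within distance $k^{-1/2}$ of the diagonal, has not been established near general singular points. Exponential decay is known for manifolds (see \cite{mm} and references therein), for orbifolds \cite{dlm}, and for the sections vanishing on a smooth submanifold \cite{f1}. For normal spaces there are logarithmic asymptotics \cite{cmm}, and for very general measures there is localization in a weak sense, without a rate \cite{f2}.

Our main result gives exponential decay for all $M$, and for all linear series defined by a fixed system of equations. Let $E\subset R^{\oplus q}$ be a graded submodule, for example a homogeneous ideal, and let $\Pi^E_k$ be the orthogonal projector of $L^2(X)^{\oplus q}$ onto $E_k$. Thus $\Pi_k=\Pi_k^R$.

\begin{thm}\label{thm:decay}
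For every $M$ and $E$ there are $C,c>0$ such that, for all $k\ge1$ and all $x,y\in X$,
$$\big\|\Pi^E_k(x,y)\big\|\le C\,k^d\,e^{-c\,\sqrt k\,\dist(m_x,m_y)}.$$
\end{thm}

The proof also shows that the product estimate of Berezin--Toeplitz quantization holds on $M$ in operator norm, with the same rate as on a manifold. Set $T_k(f):=\Pi^E_k\,f\,\Pi^E_k$.

\begin{cor}\label{cor:toeplitz}
For Lipschitz functions $f,f'$ on $M$ and $k\ge 1$,
\begin{align*}
\big\|[\Pi_k^E,f]\big\|&\le C\,\Lip(f)\,k^{-1/2},\\
\big\|T_k(f)\,T_k(f')-T_k(ff')\big\|&\le C\,\Lip(f)\,\Lip(f')\,k^{-1}.
\end{align*}
\end{cor}

For $M=\PP$, the question of localization is a well-known problem in operator theory. Given $\tau>0$, let $\mathcal H_\tau$ be the Hilbert space on the unit ball of $V$ with reproducing kernel $(1-\langle z,w\rangle)^{-\tau}$. The values $\tau=1$, $N+1$, $N+2$ give the Drury--Arveson, Hardy and Bergman spaces. For a graded submodule $E\subset S^{\oplus q}$, consider the compressions of the multiplication operators $M_{z_i}$ to $E^\perp\subset\mathcal H_\tau^{\oplus q}$. Arveson conjectured that their commutators with their adjoints lie in the Schatten class $\mathcal C_p$ for $p>N+1$ (\cite{a1}, \cite{a2}). Douglas conjectured that it suffices for $p$ to exceed the dimension of the quotient \cite{dg}.

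Known cases include monomial submodules \cite{a2}, principal ideals and at most three variables \cite{gw}, certain unions of varieties \cite{ks}, and cones with an isolated singularity (\cite{ee}; see also \cite{dty}). I know of no earlier proof that the commutators are compact in general.

\begin{thm}\label{thm:AD}
The Arveson--Douglas conjecture holds. More precisely, let $E\subset S^{\oplus q}$ be any graded submodule, let $\tau>0$, and let $Z_0,\dots,Z_N$ be the compressions of the $M_{z_i}$ to $E^\perp$, or their restrictions to $\overline E$. Then $[Z_i^*,Z_j]$ has norm $O(1/k)$ on the homogeneous part of degree $k$. Consequently $[Z_i^*,Z_j]\in\mathcal C_p$ for every $p$ greater than the Krull dimension of $S^{\oplus q}/E$ in the first case, and for every $p>N+1$ in the second.
\end{thm}

Let us return to group actions. The next three statements extend Theorems 1.1, 1.2 and 1.3 of \cite{gp} to singular varieties. In the last two we obtain the leading term only, whereas \cite{gp} gives complete expansions.

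\begin{thm}\label{thm:rapid}
Let $G$ be any compact connected Lie group acting as above, with $0\notin\Phi(M)$, and fix $\epsilon>0$. Then $\Pi_{\bnu}(x,y)=O(|\bnu|^{-\infty})$ as $\bnu\to\infty$, uniformly for $\dist(x,G\cdot y)\ge|\bnu|^{\epsilon-1/2}$.
\end{thm}

Now let $G=SU(2)$, and write $\nu$ for the dimension of the representation $\bnu$. As in \cite{gp}, set
$$\beta:=\begin{pmatrix}\imath&0\\0&-\imath\end{pmatrix},\qquad
A(w):=\imath\begin{pmatrix}0&w\\ \overline w&0\end{pmatrix}\quad(w\in\CC).$$
Let $T$ be the torus generated by $\beta$, let $\mathfrak p:=A(\CC)$, and let $\xi_\PP$ be the vector field on $\PP$ induced by $\xi\in\mathfrak g$.

\begin{defn}\label{defn:lambda}
Given $x\in X$, define $\lambda>0$ by $2\lambda:=\max_{g}\langle\Phi(m_x),\Ad_g\beta\rangle$. We move $x$ in its orbit so that the maximum is attained at $g=I$. Then $\Phi(m_x)$ vanishes on $\mathfrak p$, and the stabilizer $G_x$ is a finite subgroup of $T$. Let $c_1,c_2>0$ be the eigenvalues of the quadratic form $w\mapsto\|A(w)_\PP(m_x)\|_\omega^2/(2\lambda)$ on $\CC=\mathbb R^2$.
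\end{defn}

On the diagonal, the singularity enters only through its multiplicity.

\begin{thm}\label{thm:diagonal}
Let $G=SU(2)$ and $0\notin\Phi(M)$. For every $x\in X$, as $\nu\to+\infty$,
$$\Pi_{\bnu}(x,x)=\frac{1}{2\lambda\,\mult_{m_x}M}\left(\frac{\nu}{2\pi\lambda}\right)^d
\left[\sum_{e^{\vartheta\beta}\in G_x}\frac{2\,e^{-\imath(\nu-1)\vartheta}}{\prod_{j=1}^2\sqrt{1+c_j+(1-c_j)\,e^{2\imath\vartheta}}}+o(1)\right],$$
with the principal branch of the square root.
\end{thm}

The elements $\pm I$, when they lie in $G_x$, contribute $(\pm1)^{\nu-1}$. The numerical factors in the other terms differ from those printed in \cite{gp}; Example \ref{exmp:cubics} tests ours.

For the near-diagonal statement we use Heisenberg local coordinates \cite{sz}. Choose holomorphic coordinates $z$ on $\PP$ centered at $m_x$, and a local holomorphic section $\mathbf e(z)\in V$ of $\mathcal O_\PP(-1)$, such that $\mathbf e(0)=x$ and
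\begin{equation}\label{eqn:HLC}
\varphi(z):=\log|\mathbf e(z)|_h^2=|z|^2+O(|z|^3).
\end{equation}
This can be done with uniform bounds at all points of $\PP$. Write $x+(\theta,z):=e^{\imath\theta-\varphi(z)/2}\,\mathbf e(z)$, and $x+z:=x+(0,z)$.

\begin{thm}\label{thm:near}
In the situation of Theorem \ref{thm:diagonal}, suppose that $G_x\subset\{\pm I\}$, and set $k:=\lfloor\nu/(2\lambda)\rfloor$. Fix $C>0$. Uniformly for $x_j=x+z_j\in X$ with $|z_j|\le C\nu^{-1/2}$,
$$\Pi_{\bnu}(x_1,x_2)=\frac1{2\lambda}\sum_{g=\pm I\in G_x}(\pm1)^{\nu-1}\,\Pi_k(g\,x_1,x_2)+o\big(\nu^d\big).$$
\end{thm}

All these results come from one inequality, Proposition \ref{prop:key}: the distance of a section from $E_k$ is controlled by its distances from the local sections of $E$ on balls of radius $r\asymp k^{-1/2}$. This is a statement of cohomology with bounds. The classical scheme for proving such statements (\cite{ho}, \S7.6) uses a free resolution with fixed metrics, and loses a power of $k$ in each division near the singularities. The relevance of division with bounds to Arveson's conjecture was pointed out by Shalit \cite{sh}.

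The new idea is to let the metrics on the resolution depend on $r$. At $m\in\PP$, we measure generators and syzygies after the projective dilation that magnifies the ball $B(m,r)$ to unit size. The dilated resolutions form a relatively compact family whose limits are again resolutions, so division has uniform bounds. The price is curvature of size $r^{-2}$, and $A^{\otimes k}$ absorbs it when $r$ is a large multiple of $k^{-1/2}$.

Several ingredients are borrowed. Division in families rests on Douady's privileged neighborhoods \cite{dy}. The limits of \S\ref{sctn:limits} are branchvarieties in the sense of Alexeev and Knutson \cite{ak}, and Lemmata \ref{lem:finite} and \ref{lem:regularity} are a normed version of their compactness theorem. The passage from a spectral gap to exponential decay is the band matrix argument of \cite{dms}. The exponential tilting in Lemma \ref{lem:domination} is a standard device; compare \cite{fw}.

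\section{Examples}

\begin{exmp}\label{exmp:monomial}
Let $E=(z_1^s)\subset S$ and $\tau=1$, so that $\|z^\alpha\|^2=\alpha!/|\alpha|!$. For $f=z_1^s\,z_0^{k-s}\in E_k$ we have $M_{z_1}^*f\in E^\perp$ and $\|M_{z_1}^*f\|^2=(s/k)\,\|f\|^2$. If $s\ge2$, then on the quotient $[Z_1^*,Z_1]\,z_0^k=z_0^k/(k+1)$. So the rate in Theorem \ref{thm:AD} is optimal, and the constant in (\ref{eqn:second form}) below must depend on $E$.
\end{exmp}

\begin{exmp}\label{exmp:cubics}
Let $V=\mathrm{Sym}^3(\CC^2)$, with its standard norm. The null cone consists of the cubics with a multiple root. It defines a quartic surface $M\subset\PP^3$, which has a cuspidal edge of multiplicity $2$ along the twisted cubic. If $m_x$ lies on the edge, then $2\lambda=3$, $c_1=c_2=1$, and $G_x$ is cyclic of order $3$. Theorem \ref{thm:diagonal} gives $\Pi_{\bnu}(x,x)\sim\frac12\,(\nu/3\pi)^2$ if $\nu\equiv1\pmod 3$, and $o(\nu^2)$ otherwise.

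On the other hand, the restriction of $R_l$ to the twisted cubic is irreducible of dimension $3l+1$. Hence $\Pi_{\bnu}(x,x)$ equals $\Pi_l(x,x)$ if $\nu=3l+1$, and vanishes otherwise. By Lemma \ref{lem:peak} the two answers agree.
\end{exmp}

\begin{exmp}\label{exmp:cusp}
Dilating the cubic $z_0z_2^2=z_1^3$ by $1/r$ at its cusp gives the curve $z_0z_2^2=r\,z_1^3$. As $r\to0$ the ideals tend to $(z_0z_2^2)$, which is not reduced. However, the function $\eta:=z_0z_2/\sqrt r$ stays of size one on the dilated curves, and satisfies $\eta^2=z_0z_1^3$. The limit that keeps track of norms is therefore a reduced curve which is finite over $\PP^2$ but not embedded in it. This is the reason for the construction in \S\ref{sctn:limits}.
\end{exmp}

\section{Preliminaries}

The aim of this Section is Proposition \ref{prop:key}. We fix $M$ and $E\neq0$, and let $\mathcal E\subset\mathcal O_M^{\oplus q}$ be the coherent analytic sheaf on $\PP$ associated to $E$. Local sections of $\mathcal O(k)$ are identified with homogeneous functions of degree $k$, whose pointwise norm is $|f|([z])=|f(z)|/|z|_h^k$. The constants $C,c>0$ may change from line to line, and are independent of $k$.

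\subsection{Recalls from complex geometry}\label{sctn:recalls}

\textbf{(a) Mean values.} Let $Y$ be an analytic subset of pure dimension $d$ of a ball in $\CC^N$ centered at $0\in Y$, and let $f$ be holomorphic on $Y$. With respect to Euclidean volume, the function
\begin{equation}\label{eqn:lelong}
t\longmapsto\frac{d!}{\pi^d\,t^{2d}}\int_{Y\cap\{|z|<t\}}|f|^2
\end{equation}
is non-decreasing, and tends to $\mult_0(Y)\,|f(0)|^2$ as $t\to0$ (\cite{sk}; \cite{de}, Ch.~III, \S\S5 and 7). In view of (\ref{eqn:HLC}), if $t\asymp k^{-1/2}$, $m\in M$, and $f$ is a holomorphic section of $A^{\otimes k}$ on $M\cap B(m,t)$, then
\begin{equation}\label{eqn:mean}
|f|^2(m)\le C\,t^{-2d}\int_{M\cap B(m,t)}|f|^2\,\dd V_M,\qquad \mathrm{vol}\big(M\cap B(m,t)\big)\le C\,t^{2d}.
\end{equation}

\textbf{(b) The $L^2$ estimate} (\cite{de}, Ch.~VIII, Theorem 6.1). Let $U$ be $\PP$ or a Stein open subset of it. Let $F$ be a Hermitian holomorphic vector bundle such that $F\otimes K_\PP^{-1}$ has curvature $\ge k\,\omega\otimes\mathrm{id}$ in the sense of Nakano. Then every $\dbar$-closed $F$-valued $(0,j)$-form $v\in L^2(U)$, $j\ge1$, equals $\dbar u$ for some $u$ with $\|u\|^2\le C\,k^{-1}\|v\|^2$. The constant is independent of $U$ and $F$.

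\textbf{(c) Privileged neighborhoods} (\cite{dy}, \S7). Let $L_\bullet$ be a finite complex of free analytic sheaves of finite rank near $0\in\CC^N$, in degrees $\ge0$, and exact in positive degrees. Then $0$ has arbitrarily small compact convex neighborhoods $Q$ with the following property. The Banach spaces $B(Q,L_i)$ of sections which are continuous on $Q$ and holomorphic inside form a complex which is exact in positive degrees, and all of whose differentials have closed range.

\textbf{(d) Kleiman's criterion} (\cite{hl}, Theorem 1.7.8 and Lemma 1.7.6). Consider a set of coherent sheaves $\mathcal F$ on $\PP$ with the same Hilbert polynomial, of degree $d$. Suppose that there is $C$ such that each $\mathcal F$ admits a regular sequence of hyperplanes $H_1,\dots,H_d$ with $h^0(\mathcal F|_{H_1\cap\dots\cap H_i})\le C$ for $0\le i\le d$. Then the Castelnuovo--Mumford regularities of these sheaves are bounded.

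\medskip
We shall use (c) in the following form.

\begin{lem}\label{lem:perturbation}
Let $\sd^j$, $j\in\mathbb N\cup\{\infty\}$, be differentials on the same free sheaves $L_\bullet$ over a neighborhood $U$ of $0$. Suppose that $\sd^j\to\sd^\infty$ locally uniformly, and that $(L_\bullet,\sd^\infty)$ is as in (c). Then there are a neighborhood $U'\subset U$ of $0$ and $C>0$ with the following property. For all large $j$, every section $c$ over $U$ of the image sheaf of $\sd^j$ equals $\sd^js$ on $U'$, with $\sup_{U'}|s|\le C\sup_U|c|$.
\end{lem}

\begin{proof}
Choose $Q\subset U$ as in (c), and let $s\in B(Q,L_i)$, $i\ge1$. By two applications of the open mapping theorem, there is $v\in B(Q,L_{i+1})$ with $\|s-\sd^\infty v\|\le C\|\sd^\infty s\|$ and $\|v\|\le C\|s\|$. Hence, for large $j$ independent of $s$,
$$\|s-\sd^jv\|\le C\,\|\sd^js\|+\tfrac12\,\|s\|.$$
By Cartan's Theorem B, $c$ has a preimage under $\sd^j$ in $B(Q,L_i)$. If $s$ is a preimage, so is $s-\sd^jv$. Thus the infimum $\iota$ of the norms of the preimages satisfies $\iota\le C\|c\|+\iota/2$. Take for $U'$ the interior of $Q$.
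\end{proof}

\subsection{The linear resolution}

Let $P$ be a finitely generated graded $S$-module. We say that $P$ is \textit{$a$-linear} if $\mathrm{Tor}_i^S(P_{\ge a},\CC)$ is concentrated in degree $a+i$ for every $i$. This holds if the associated sheaf $\mathcal P$ is $a$-regular and $P_k=H^0(\mathcal P(k))$ for all $k\ge a$ (\cite{ei}, Ch.~4). Set
$$W_i(P):=\ker\big(\Lambda^iS_1\otimes P_a\to\Lambda^{i-1}S_1\otimes P_{a+1}\big),\qquad F_i(P):=W_i(P)\otimes\mathcal O(-a-i),$$
where the arrow is the Koszul map. Thus $W_0(P)=P_a$, and $W_i(P)=0$ for $i>N+1$. Contraction with $z\in V=S_1^\vee$ defines $\sd_i:F_i\to F_{i-1}$ for $i\ge1$, and multiplication defines $\sd_0:F_0\to\mathcal P$. The following fact is standard.

\begin{lem}\label{lem:resolution}
If $P$ is $a$-linear, then $F_\bullet(P)$ is a resolution of $\mathcal P$, and the numbers $\dim W_i(P)$ depend only on $a$ and the Hilbert function of $P$.
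\end{lem}

\begin{proof}
The Koszul complex $\Lambda^\bullet S_1\otimes S\otimes P_{\ge a}$ of the regular sequence $z_j\otimes1-1\otimes z_j$ is a resolution of $P_{\ge a}$ by graded free $S$-modules. It contains $W_\bullet(P)\otimes S$ as a subcomplex. By $a$-linearity, the inclusion becomes a quasi-isomorphism after applying $\otimes_S\CC$. By the graded Nakayama lemma it is itself a quasi-isomorphism. Taking Hilbert series, $\sum_i(-1)^i\dim W_i\,t^{a+i}=(1-t)^{N+1}\sum_{k\ge a}\dim P_k\,t^k$.
\end{proof}

\subsection{Limits of projective transforms}\label{sctn:limits}

For $g\in GL(V)$, let $gR$ be the coordinate ring of $gM$, and set $gE:=\{p\circ g^{-1}:p\in E\}$. In this subsection and the next, the norm of a homogeneous element of $gR$ or $gE$ is its maximum modulus on the Euclidean unit sphere of $g\widehat M$.

Given a sequence $g_j$, write $M_j$, $R^j$, $E^j$ for $g_jM$, $g_jR$, $g_jE$. For each $k$, identify the normed spaces $R^j_k$ with one Euclidean space, by isomorphisms which are bounded, with their inverses, independently of $j$. The norms are submultiplicative, and the coordinates have norm $\le1$. So there is a subsequence along which the following converge in every degree: the norms, the multiplication maps, the maps $S_k\to R_k^j$, the kernels of the latter, and the subspaces $E^j_k$. We call such a sequence \textit{convergent}.

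The limits form a graded $S$-algebra $R^\infty$, a submodule $E^\infty\subset(R^\infty)^{\oplus q}$, and an ideal $I^\infty\subset S$. They have the Hilbert functions of $R$, $E$ and $I(M)$. The zero set $M_\infty\subset\PP$ of $I^\infty$ has dimension $d$, and each of its neighborhoods contains $M_j$ for large $j$.

Choose linear forms $y=(y_0,\dots,y_d)$ with no common zero on $M_\infty$, and set $S':=\CC[y]$. For large $j$ we have $|z|\le C\,|y(z)|$ on $\widehat M_j$, and $y:\widehat M_j\to\CC^{d+1}$ is a branched covering of degree $D:=\deg M$. Summing over its fibers gives $S'$-linear trace maps $\Tr_j:R^j\to S'$, which in each degree are bounded independently of $j$. Passing to a further subsequence, we may assume that they converge to an $S'$-linear map $\Tr:R^\infty\to S'$.

\begin{lem}\label{lem:finite}
The algebra $R^\infty$ is reduced. As an $S'$-module it is finitely generated and torsion free of rank $D$, and the bilinear form $\Tr(pp')$ is non-degenerate.
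\end{lem}

\begin{proof}
The identity $\|p^s\|=\|p\|^s$ for homogeneous $p$ passes to the limit. Since the nilradical is graded, $R^\infty$ is reduced.

A homogeneous $p\in R^j$ satisfies its characteristic equation, which is monic of degree $D$. By Newton's identities, the other coefficients are universal polynomials without constant term in $\Tr_j(p),\dots,\Tr_j(p^D)$. This equation also passes to the limit. The radical of the trace form on $R^\infty$ is graded, and a homogeneous $p$ in it therefore satisfies $p^D=0$. So the form is non-degenerate. Torsion elements lie in the radical, so $R^\infty$ is torsion free.

The growth of the Hilbert function shows that at most $D$ homogeneous elements can be independent over $S'$. Let $p_1,\dots,p_s$ be a maximal such set. By non-degeneracy, $p\mapsto(\Tr(pp_i))_i$ embeds $R^\infty$ in $(S')^{\oplus s}$. Hence $R^\infty$ is finitely generated, and its Hilbert polynomial gives $s=D$.
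\end{proof}

\begin{lem}\label{lem:regularity}
There is an integer $a$, depending only on $M$ and $E$, such that for every convergent sequence $R^\infty$ and $E^\infty$ are $a$-linear, and agree in degrees $\ge a$ with the global sections of their sheaves.
\end{lem}

\begin{proof}
Let $\mathcal R^\infty$ and $\mathcal E^\infty$ be the associated sheaves on $\PP$. By Lemma \ref{lem:finite}, $\mathcal R^\infty$ is the direct image of $\mathcal O_Y$, where $Y=\mathrm{Proj}\,R^\infty$ is reduced, of pure dimension $d$ and degree $D$, and finite over $\PP$.

General hyperplanes $H_1,\dots,H_d$ form a regular sequence for $\mathcal R^\infty$, $\mathcal E^\infty$ and $(\mathcal R^\infty)^{\oplus q}/\mathcal E^\infty$. By Bertini's theorem in characteristic zero (\cite{jo}, Th\'eor\`eme 6.3), the preimage in $Y$ of $L=H_1\cap\dots\cap H_i$ is reduced. It has pure dimension $d-i$ and degree $D$, so it has at most $D$ components. Therefore $h^0(\mathcal R^\infty|_L)\le D$. Since $\mathcal E^\infty|_L$ embeds in $(\mathcal R^\infty|_L)^{\oplus q}$, also $h^0(\mathcal E^\infty|_L)\le qD$.

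By (d), all these sheaves are $a$-regular for a single $a$. Increase $a$ so that the Hilbert functions of $R$ and $E$ are polynomial for $k\ge a$. By torsion freeness, $E_k^\infty\to H^0(\mathcal E^\infty(k))$ is injective. For $k\ge a$ both sides have the same dimension, so it is bijective. The same applies to $R^\infty$.
\end{proof}

From now on $a$ is fixed. Constant sequences are convergent, so the Lemma applies to all the $gR$ and $gE$ as well.

\subsection{Uniform division}

View an element of $W_i(gE)$ as an $i$-linear map $V^i\to(gE)_a$, with the operator norm. Together with the Fubini--Study metric on $\mathcal O(1)$, this gives a pointwise norm on $F_i(gE)$. Let $\mathcal K_i(gE)$ be the image of $\sd_i$. For $i\ge1$ it is a subsheaf of $F_{i-1}(gE)$. For $i=0$ it is the sheaf of $gE$, whose sections are $\CC^q$-valued functions on $gM$. Let $o:=[1:0:\dots:0]$.

\begin{prop}\label{prop:division}
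For every $\rho\in(0,1]$ there are $\rho',C>0$ with the following property. For all $g\in GL(V)$ and all $i$, every section $c$ of $\mathcal K_i(gE)$ over $B(o,\rho)$ equals $\sd_is$ on $B(o,\rho')$, for a section $s$ of $F_i(gE)$ with $\sup|s|\le C\sup|c|$.
\end{prop}

\begin{proof}
Otherwise there would be $g_j$ for which $\rho'=1/j$ and $C=j$ fail. So it suffices to find, for a convergent sequence, $\rho'$ and $C$ that work for all large $j$.

The $W_i(E^j)$ are the kernels of a convergent sequence of linear maps. By Lemmata \ref{lem:resolution} and \ref{lem:regularity}, they have the same dimension as $W_i(E^\infty)$, so they converge to it. The same holds for the $W_i(R^j)$. In convergent bases, and in the chart $z_0=1$, the complexes $F_\bullet(E^j)$ therefore satisfy the hypotheses of Lemma \ref{lem:perturbation}. This settles the case $i\ge1$.

Let $i=0$, and write $f$ for the given section. If $o\notin M_\infty$, then $M_j$ eventually misses a fixed neighborhood of $o$, and we take $s=0$. Suppose $o\in M_\infty$.

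Regularity is computed by local cohomology, so it is the same over $S'$ as over $S$. Hence $R_a^\infty$ generates $R^\infty_{\ge a}$ over $S'$, and contains independent elements $p_1,\dots,p_D$. Choose $p^j_u\in R^j_a$ converging to $p_u$, and set
$$\Gamma^j:=\big(\Tr_j(p^j_u\,p^j_v)\big)_{u,v},\qquad\Delta_j:=\det\Gamma^j\in S'_{2aD}.$$
By Lemma \ref{lem:finite}, $\Delta_j\to\Delta_\infty\ne0$.

The fiber through $o$ of the projection $[y]:M_\infty\to\PP^d$ is finite. Choose $\rho_1<\rho$ so that $\partial B(o,\rho_1)$ misses it. There is then a neighborhood $U$ of $[y](o)$ such that $M_j\cap[y]^{-1}(U)$ misses $\partial B(o,\rho_1)$ for all large $j$. Restrict $f$ to $B(o,\rho_1)$ and extend it by zero; it becomes holomorphic on $M_j\cap[y]^{-1}(U)$. The fiberwise sums $\Tr_j(fp_v^j)$ are bounded by $C\,|y|^a\sup|f|$, and are holomorphic on the cone over $U$ by Riemann's extension theorem. Cramer's rule on the general fiber gives
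$$\Delta_j\,f=\sum_{u,v}\mathrm{adj}(\Gamma^j)_{uv}\,\Tr_j\big(fp^j_v\big)\,p^j_u.$$
In other words, on a fixed neighborhood of $o$ in $\PP$ we have $\Delta_jf=\sd_0c$, where $c$ is a section of $F_0(R^j)^{\oplus q}(2aD)$ with $\sup|c|\le C\sup|f|$.

It remains to divide by $\Delta_j$. Consider the mapping cone of
$$\Delta_j:F_\bullet(E^j)\longrightarrow F_\bullet(R^j)^{\oplus q}(2aD).$$
These cones converge. The limit is exact in positive degrees, because $\Delta_\infty$ is not a zero divisor in $R^\infty$. Since $f$ is locally in the image of $F_0(E^j)$, the section $c$ lies in the image sheaf of the last differential $(v,s)\mapsto\sd_1v+\Delta_js$ of the cone. Lemma \ref{lem:perturbation} gives $c=\sd_1v+\Delta_js$ on a fixed neighborhood of $o$, with $\sup|s|\le C\sup|f|$. Applying $\sd_0$, we get $\Delta_j(f-\sd_0s)=0$. For large $j$, $\Delta_j$ vanishes on no component of $M_j$, so $f=\sd_0s$.
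\end{proof}

\begin{rem}
For Theorem \ref{thm:AD} only the case $M=\PP$ is needed. Then $R^\infty=S$, and Proposition \ref{prop:division} follows at once from Lemma \ref{lem:perturbation}, applied to the complexes $F_\bullet(E^j)\to\mathcal O^{\oplus q}$.
\end{rem}

\subsection{Metrics adapted to the scale $k^{-1/2}$}

Write $W_i$, $F_i$, $\mathcal K_i$ for the objects attached to $E$. For $m\in\PP$ and $0<r\le1$, let $g_{m,r}$ be a unitary map taking $m$ to $o$, followed by $\mathrm{diag}(1,1/r,\dots,1/r)$. If $t=\dist(m,[z])$, then $|g_{m,r}z|^2=|z|^2(\cos^2t+r^{-2}\sin^2t)$. Hence, with absolute constants,
\begin{equation}\label{eqn:slow}
|g_{m,r}\,z|\asymp|z|\,\big(1+\dist(m,[z])/r\big)\qquad(z\in V\setminus\{0\}).
\end{equation}
For $\rho\le1$, the image of $B(m,\rho r)$ lies between $B(o,\rho/2)$ and $B(o,2\rho)$.

The map $g_{m,r}$ identifies $W_i$ with $W_i(g_{m,r}E)$. Let $\|\cdot\|_{m,r}$ be the resulting norm on $W_i$. Explicitly,
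$$\|s\|_{m,r}=\sup\big\{|s(v_1,\dots,v_i)(z)|:\ z\in\widehat M,\ |g_{m,r}z|\le1,\ |g_{m,r}v_j|\le1\big\}.$$
By (\ref{eqn:slow}), the norms $\|\cdot\|_{m,r}$ and $\|\cdot\|_{m',r}$ are uniformly equivalent when $\dist(m,m')\le4r$.

Take a partition of unity $\{\psi_\gamma\}$ subordinate to a cover of $\PP$ by balls $B(m_\gamma,r)$ with bounded overlap, whose first and second derivatives are $O(r^{-1})$ and $O(r^{-2})$. Let $H_{i,\gamma}$ be a Hermitian form on $W_i$ whose norm is equivalent to $\|\cdot\|_{m_\gamma,r}$, with constants depending only on $\dim W_i$. Then
$$H_i:=\sum_\gamma\psi_\gamma\,H_{i,\gamma}$$
is a Hermitian metric on the trivial bundle $\PP\times W_i$, uniformly equivalent to $\|\cdot\|_{m,r}$ on each ball $B(m,r)$. On $B(m_\gamma,r)$, write $H_i$ as a matrix in an $H_{i,\gamma}$-orthonormal basis. This matrix and its inverse are bounded, and its first and second derivatives are $O(r^{-1})$ and $O(r^{-2})$. So the curvature of $H_i$ has norm at most $C\,r^{-2}$, with $C$ independent of $r$.

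Give $F_i(k)=W_i\otimes\mathcal O(k-a-i)$ the metric defined by $H_i$ and $h$. We now set
$$r:=(K/k)^{1/2},$$
and fix $K$ so large that $F_i(k)\otimes K_\PP^{-1}$ has Nakano curvature $\ge k\,\omega\otimes\mathrm{id}$ for all $i$ and all large $k$. Then (b) applies to $F_i(k)$, and solving $\dbar$ gains a factor $Cr$. By (\ref{eqn:slow}), the maps $\sd_i$ are pointwise bounded, uniformly in $k$.

In the rest of this Section, $k$ is large, and $L^2$ norms are taken with respect to $r^{-2N}\dd V_\PP$ for sections of $F_i(k)$, and $r^{-2d}\dd V_M$ for sections of $\mathcal E(k)$.

\begin{lem}\label{lem:lift}
For every $\rho\in(0,1]$ there are $\rho^*\in(0,\rho)$ and $C>0$ with the following property. For all $m\in\PP$ and all $i$, every $L^2$ section $c$ of $\mathcal K_i(k)$ over $B(m,\rho r)$ equals $\sd_is$ on $B(m,\rho^*r)$, with $\|s\|\le C\|c\|$.
\end{lem}

\begin{proof}
By (\ref{eqn:HLC}), $\mathcal O(k)$ has a holomorphic frame on $B(m,r)$ whose norm is bounded above and below. Dividing by it removes the twist. By (\ref{eqn:mean}), applied to $M$ or to $\PP$, the supremum of $|c|$ on $B(m,\rho r/2)$ is at most $C\|c\|$. Transport by $g_{m,r}$ changes the pointwise norms on $B(m,r)$ by bounded factors. Now apply Proposition \ref{prop:division} with radius $\rho/4$, and transport back.
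\end{proof}

\subsection{Reduction to local approximation}

Define $\rho_0:=1$ and $\rho_{i+1}:=\min\{\rho_i/4,(\rho_i/2)^*\}$. Let $\{m_\alpha\}\subset\PP$ be a maximal set of points at mutual distance $\ge\rho_{N+2}\,r/3$. For $0\le i\le N+2$, let $\mathcal U_i$ be the cover of $\PP$ by the balls $B(m_\alpha,\rho_ir)$. Set $B_\alpha:=B(m_\alpha,r)$; each $B_\alpha$ meets a bounded number of the others. The cover $\mathcal U:=\mathcal U_{N+2}$ has a partition of unity $\{\chi_\alpha\}$ with $|\dd\chi_\alpha|\le C/r$.

The squared norm of a \v{C}ech cochain is the sum of the squared $L^2$ norms of its components. In each degree, the coboundary $\delta$ is bounded uniformly in $k$.

\begin{lem}\label{lem:free}
Fix $p\ge1$ and $j\ge0$. Let $c$ be a $p$-cocycle on $\mathcal U$ of $\dbar$-closed $L^2$ forms of type $(0,j)$ with values in $F_i(k)$. Then $c=\delta b$, where $b$ is a cochain of such forms and $\|b\|\le C\|c\|$.
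\end{lem}

\begin{proof}
We argue by induction on $p$, as in \cite{ho}, \S7.6. Set $b'_{\alpha_1\dots\alpha_p}:=\sum_\alpha\chi_\alpha\,c_{\alpha\alpha_1\dots\alpha_p}$. Then $\delta b'=c$, $\|b'\|\le C\|c\|$ and $\|\dbar b'\|\le Cr^{-1}\|c\|$. Moreover $\dbar b'$ is a $(p-1)$-cocycle.

If $p=1$, then $\dbar b'$ is a global form. By (b) it equals $\dbar u$ with $\|u\|\le C\|c\|$, and we take $b:=b'-u$.

If $p>1$, then by induction $\dbar b'=\delta b''$, with $\dbar b''=0$ and $\|b''\|\le Cr^{-1}\|c\|$. Intersections of the balls of $\mathcal U$ are Stein, so (b) gives a cochain $u$ with $\dbar u=b''$ and $\|u\|\le C\|c\|$. We take $b:=b'-\delta u$.
\end{proof}

For an open set $B\subset\PP$, let $\mathcal A_k(B)$ be the $L^2$ closure of the space of square integrable sections of $\mathcal E(k)$ over $B$.

\begin{prop}\label{prop:key}
There is $C>0$ such that, for all large $k$ and every $L^2$ section $u$ of $(A^{\otimes k})^{\oplus q}$ on $M$,
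\begin{equation}\label{eqn:key}
\dist(u,E_k)^2\le C\sum_\alpha\dist\big(u|_{B_\alpha},\,\mathcal A_k(B_\alpha)\big)^2.
\end{equation}
\end{prop}

\begin{proof}
Let $f_\alpha$ be any $L^2$ sections of $\mathcal E(k)$ over $B_\alpha$, and set $\varepsilon^2:=\sum_\alpha\|u-f_\alpha\|_{B_\alpha}^2$. Then $c^0:=\delta(f_\alpha)$ is a $1$-cocycle on $\mathcal U_0$ with values in $\mathcal K_0(k)$, and $\|c^0\|\le C\varepsilon$.

Suppose that $c^i$ is an $(i+1)$-cocycle on $\mathcal U_i$ with values in $\mathcal K_i(k)$, of norm $\le C\varepsilon$. If the balls of $\mathcal U_{i+1}$ with indices $\alpha_0,\dots,\alpha_{i+1}$ have a common point, then the intersection of the corresponding balls of $\mathcal U_i$ contains $B(m_{\alpha_0},\rho_ir/2)$. So Lemma \ref{lem:lift} gives an $F_i(k)$-valued cochain $s^i$ on $\mathcal U_{i+1}$ with $\sd_is^i=c^i$ and $\|s^i\|\le C\varepsilon$. The cocycle $c^{i+1}:=\delta s^i$ takes values in $\ker\sd_i=\mathcal K_{i+1}(k)$. The process ends with $c^{N+2}=0$, because $F_{N+2}=0$.

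Restrict everything to $\mathcal U$, and set $b^{N+2}:=0$. Suppose that $c^{i+1}=\delta b^{i+1}$, where $b^{i+1}$ has values in $\mathcal K_{i+1}(k)$ and norm $\le C\varepsilon$. Then $s^i-b^{i+1}$ is a cocycle with values in $F_i(k)$. By Lemma \ref{lem:free} it equals $\delta v^i$, with $v^i$ holomorphic and $\|v^i\|\le C\varepsilon$. Setting $b^i:=\sd_iv^i$, we get $\delta b^i=c^i$.

For $i\ge1$ we have $\|b^i\|\le C\varepsilon$, since $\sd_i$ is pointwise bounded. For $i=0$ the map $\sd_0$ involves restriction to $M$. By (\ref{eqn:mean}), the bound $\|b^0\|\le C\varepsilon$ holds after halving the radii of the balls of $\mathcal U$, and the halved balls still cover $\PP$.

The sections $f_\alpha-b^0_\alpha$ glue to an element $f\in H^0(\PP,\mathcal E(k))=E_k$, and $\|u-f\|\le C\varepsilon$.
\end{proof}

\section{The proofs}

From here on, $L^2$ norms are those of $L^2(X)$. This does not affect (\ref{eqn:key}).

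\subsection{Theorem \ref{thm:decay}}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We may assume that $k$ is large. In the space of $L^2$ sections of $(A^{\otimes k})^{\oplus q}$, let $Q_\alpha$ be the orthogonal projector onto the sections which are supported in $B_\alpha$ and orthogonal to $\mathcal A_k(B_\alpha)$. Set $\mathcal L:=\sum_\alpha Q_\alpha$. This operator vanishes on $E_k$, and its norm is at most the overlap bound $C_0$ of the cover. The sum on the right hand side of (\ref{eqn:key}) is $\langle\mathcal Lu,u\rangle$, so $\mathcal L\ge c$ on $E_k^\perp$. Therefore
\begin{equation}\label{eqn:iteration}
\big\|(1-\mathcal L/C_0)^j-\Pi_k^E\big\|\le e^{-cj}\qquad(j\ge0).
\end{equation}
Each application of $\mathcal L$ enlarges supports by at most $2r$.

By (\ref{eqn:mean}), evaluation at $x$ of a given component of $f\in E_k$ can be written as $\langle f,a_x\rangle$, where $a_x$ is supported in $B(m_x,r)$ and $\|a_x\|\le Ck^{d/2}$. The entries of $\Pi^E_k(x,y)$ are then of the form $\langle\Pi_k^Ea_y,a_x\rangle$. In particular they are $O(k^d)$. If $2r(j+1)\le\dist(m_x,m_y)$, then $\langle(1-\mathcal L/C_0)^ja_y,a_x\rangle=0$, and (\ref{eqn:iteration}) bounds the entries by $Ck^de^{-cj}$. Take the largest such $j$.
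\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toeplitz}]
Both left hand sides are unchanged if constants are added to $f$ and $f'$, so finitely many $k$ can be absorbed in $C$. Let $s\in E_k$. On $B_\alpha$, the section $fs$ differs from a constant multiple of $s$ by at most $2r\Lip(f)\,|s|$. By (\ref{eqn:key}), $\|(1-\Pi^E_k)f\Pi_k^E\|\le Cr\Lip(f)$. Applying this also to $\overline f$ gives the first estimate. The second follows from $T_k(ff')-T_k(f)T_k(f')=\Pi^E_kf(1-\Pi_k^E)f'\Pi_k^E$.
\end{proof}

\subsection{Theorem \ref{thm:AD}}

\begin{proof}[Proof of Theorem \ref{thm:AD}]
Take $M=\PP$ and $|z|_h=|z|$, so that $X$ is the unit sphere and $H(X)$ is $\mathcal H_{N+1}$, up to a constant factor in the norm. Let $f\in E_{k+1}$. Then $\overline z_if$ is a smooth section of $\mathcal O(k)^{\oplus q}$. If $x_\alpha\in X$ lies over $m_\alpha$, then on the part of $X$ over $B_\alpha$
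$$\Big|\,\overline z_i-\frac{\overline{x}_{\alpha,i}}{\langle z,x_\alpha\rangle}\Big|\le Cr,\qquad\text{and}\qquad\frac{\overline x_{\alpha,i}}{\langle z,x_\alpha\rangle}\,f\in\mathcal A_k(B_\alpha).$$
By (\ref{eqn:key}), $\dist(\overline z_if,E_k)\le Cr\|f\|$. Let $P$ be the projector onto $\overline E$, let $Q:=1-P$, and write $M_i$ for $M_{z_i}$. Since $M_i^*f$ is the orthogonal projection of $\overline z_if$ to $S_k^{\oplus q}$, we obtain
\begin{equation}\label{eqn:second form}
\big\|Q\,M_i^*\,P\big\|\le C\,k^{-1/2}\quad\text{in degree }k+1.
\end{equation}

On each $S_k$ the inner products of the spaces $\mathcal H_\tau$ are proportional, so $P$ does not depend on $\tau$. In $\mathcal H_\tau$ one has $M_i^*=(\tau+k)^{-1}\partial_i$ on $S_{k+1}$, and the norm in (\ref{eqn:second form}) gets multiplied by $\big((N+1+k)/(\tau+k)\big)^{1/2}$. Hence (\ref{eqn:second form}) holds for every $\tau$. Furthermore, on $S_k$,
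$$[M_i^*,M_j]=\frac{\delta_{ij}}{\tau+k}-\frac{z_j\,\partial_i}{(\tau+k)(\tau+k-1)}=O(1/k),$$
because $z_j\partial_i$ has norm at most $k$ there. Finally, $M_j$ preserves $\overline E$, so that
\begin{align*}
[Z_i^*,Z_j]&=Q\,[M_i^*,M_j]\,Q-(QM_i^*P)(QM_j^*P)^*&&\text{on }E^\perp,\\
[Z_i^*,Z_j]&=P\,[M_i^*,M_j]\,P+(QM_j^*P)^*(QM_i^*P)&&\text{on }\overline E.
\end{align*}
Both operators preserve degrees, and are $O(1/k)$ in degree $k$. A finitely generated graded module of Krull dimension $e$ has dimension $O(k^{e-1})$ in degree $k$, and $\sum_kk^{e-1-p}$ converges for $p>e$.
\end{proof}

\subsection{Theorem \ref{thm:rapid}}

Henceforth $E=R$. We first need to know how $\Pi_l$ depends on $l$.

\begin{lem}\label{lem:symbol}
Fix $\epsilon\in(0,1/6)$ and $b>1$, and let $k\to+\infty$ be a real parameter. Let $x\in X$, and let $z,w$ be points of $M$ within distance $k^{\epsilon-1/2}/2$ of $m_x$. There is a smooth function $\kappa$ on $[k/b,bk]$ with $|\kappa^{(j)}|\le C_j\,k^{d-j(1-2\epsilon)}$ for all $j$, such that for the integers $l$ in this interval
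$$\Pi_l\big(x+(\theta,z),\,x+(\theta',w)\big)=e^{\imath l(\theta-\theta')}\,\kappa(l)+O\big(k^{-\infty}\big).$$
The estimates are uniform in $x$, $z$ and $w$.
\end{lem}

\begin{proof}
Let $B:=B(m_x,k^{\epsilon-1/2})$. For real $l$, let $K_l$ be the reproducing kernel of the closure of the holomorphic functions in $L^2(M\cap B,e^{-l\varphi}\dd V_M)$. Set
$$\kappa(l):=e^{-l(\varphi(z)+\varphi(w))/2}\,K_l(z,w).$$
By (\ref{eqn:mean}), the vector $u:=e^{-l\varphi(w)/2}K_l(\cdot,w)$ has norm $\le Ck^{d/2}$.

The underlying function space does not depend on $l$. If $\mathcal T_s$ is the compression to it of multiplication by $e^{-s\varphi}$, for the inner product of level $l$, then $K_{l+s}(\cdot,w)=\mathcal T_s^{-1}K_l(\cdot,w)$. Since $|\varphi|\le Ck^{2\epsilon-1}$ on $B$, we have $\|\mathcal T_s-1\|\le1/2$ for complex $s$ with $|s|\le ck^{1-2\epsilon}$. So $\kappa(l+s)$ extends holomorphically to this disc, where it is $O(k^d)$. Cauchy's inequalities bound the derivatives.

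Now let $l$ be an integer. View $u$ as a section of $A^{\otimes l}$, extended by zero outside $B$. By the reproducing property, $\Pi_lu=\Pi_l(\cdot,x+w)$. Also $Q_\alpha u=0$ unless $B_\alpha$ meets $\partial B$. So, for $j=\lfloor ck^\epsilon\rfloor$, we have $(1-\mathcal L/C_0)^ju=u$ on $B(m_x,\frac34k^{\epsilon-1/2})$. By (\ref{eqn:iteration}), $\Pi_lu-u$ is $O(k^{-\infty})$ in $L^2$ on that ball, and (\ref{eqn:mean}) gives the same bound at $z$.
\end{proof}

The complexification of $G$ preserves $\widehat M$. Fix a Borel subalgebra $\mathfrak b=\mathfrak t_\CC\oplus\mathfrak n$, and extend $\bnu$ and $\Phi$ to complex linear forms on $\mathfrak g_\CC$, with $\bnu$ vanishing on the root spaces. By (\ref{eqn:moment}), for $\xi\in\mathfrak g_\CC$ and real $s$,
\begin{equation}\label{eqn:KN}
\frac{\dd}{\dd s}\log\big|e^{-s\xi}z\big|_h^2=2\,\Re\big(\imath\,\langle\Phi(e^{-s\xi}[z]),\xi\rangle\big).
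\end{equation}
If $f\in R_l$ is a highest weight vector of weight $\bnu$ and $\xi\in\mathfrak b$, then $f(e^{-\xi}z)=e^{\imath\langle\bnu,\xi\rangle}f(z)$. Therefore
\begin{equation}\label{eqn:tilt}
|f|^2\big(e^{-\xi}m\big)=|f|^2(m)\,\exp\int_0^12\,\Re\big(\imath\,\langle\bnu-l\,\Phi(e^{-s\xi}m),\xi\rangle\big)\,\dd s.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rapid}]
At a maximum point $m$ of $|f|$ on $M$, (\ref{eqn:tilt}) forces $\bnu-l\,\Phi(m)$ to vanish on $\mathfrak b$, and hence on $\mathfrak g$. Since $0\notin\Phi(M)$, the representation $\bnu$ can occur in $R_l$ only if $l\asymp|\bnu|$. Set $k:=|\bnu|$. For a fixed $\chi\in\mathcal C^\infty_c(0,+\infty)$ we then have
$$\Pi_{\bnu}(x,y)=d_{\bnu}\int_G\overline{\chi_{\bnu}(g)}\ \sum_l\chi(l/k)\,\Pi_l\big(g^{-1}x,y\big)\,\dd g,$$
where the dimension $d_{\bnu}$ and the character $\chi_{\bnu}$ grow at most polynomially in $k$. So it suffices to show that $\sum_l\chi(l/k)\,\Pi_l(x',y)=O(k^{-\infty})$ when $\dist(x',y)\ge k^{\epsilon-1/2}$. We may assume $\epsilon<1/6$.

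If $\dist(m_{x'},m_y)\ge k^{(\epsilon-1)/2}/2$, this follows from Theorem \ref{thm:decay}. Otherwise $x'=y+(\theta,z)$ with $ck^{\epsilon-1/2}\le|\theta|\le\pi$. Apply Lemma \ref{lem:symbol} with $\epsilon/2$ in place of $\epsilon$. Each summation by parts in $l$ then gains a factor $C/(|\theta|\,k^{1-\epsilon})\le Ck^{-1/2}$.
\end{proof}

\subsection{Theorems \ref{thm:diagonal} and \ref{thm:near}}

Fix $x$ as in Definition \ref{defn:lambda}, and set $m:=m_x$ and $\mathsf m:=\mult_mM$.

\begin{lem}\label{lem:peak}
Uniformly for $x+z\in X$ with $|z|=O(l^{-1/2})$,
$$\Pi_l(x+z,x)=\mathsf m^{-1}\,(l/\pi)^d\,e^{-l|z|^2/2}+o\big(l^d\big).$$
\end{lem}

\begin{proof}
Use the kernel $K_l$ from the proof of Lemma \ref{lem:symbol}, with $k=l$. On $M\cap B$, the measure $e^{-l\varphi}\dd V_M$ is $1+o(1)$ times $e^{-l|z|^2}$ times Euclidean volume. Writing $e^{-l|z|^2}=\int_{|z|}^\infty2lt\,e^{-lt^2}\dd t$ and using (\ref{eqn:lelong}), we find
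$$\|1\|^2\sim\mathsf m\,(\pi/l)^d,\qquad\|f\|^2\ge(1-o(1))\,\mathsf m\,(\pi/l)^d\,|f(0)|^2,$$
uniformly for holomorphic $f$. Hence $K_l(0,0)\,\|1\|^2\to1$, and
$$\big\|K_l(\cdot,0)-K_l(0,0)\big\|^2=K_l(0,0)\,\big(K_l(0,0)\,\|1\|^2-1\big)=o\big(l^d\big).$$
Now apply (\ref{eqn:mean}).
\end{proof}

\subsubsection{Highest weight vectors}

Set $n:=\nu-1$ and $k:=\lfloor\nu/(2\lambda)\rfloor$. As we have seen, only the levels $l\asymp k$ contribute to $\Pi_{\bnu}$, and we consider only these. By Schur orthogonality, the projector $\mathsf B$ onto the highest weight vectors of $H(X)_{\bnu}$ satisfies
\begin{equation}\label{eqn:schur}
\mathsf B=\nu\int_G\overline{g_{11}}^{\,n}\,\mu(g)\,\dd g,\qquad\Pi_{\bnu}=\nu\int_{G/T}\mu(g)\,\mathsf B\,\mu(g)^{-1}\,\dd(gT),
\end{equation}
where $g_{11}$ is the upper left entry of $g$.

Parametrize $G/T$ by $e^{\eta/\sqrt k}\,T$, with $\eta=A(w)$ and $|w|<\pi\sqrt k/2$. Then $\nu\,\dd(gT)$ has bounded density with respect to $\dd\eta:=(2\lambda/\pi)\,\dd^2w$, and this density tends to $1$ locally uniformly. Moreover
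\begin{equation}\label{eqn:cos}
\big(e^{\eta/\sqrt k}\big)_{11}^n=\cos\big(|w|/\sqrt k\big)^n\le e^{-c|w|^2},\qquad\cos\big(|w|/\sqrt k\big)^n\to e^{-\lambda|w|^2}.
\end{equation}

We record an elementary estimate. Let $\zeta\in\mathfrak g$ be bounded, let $m'\in M$, and set $\sigma_\zeta(m'):=1+\sqrt k\,\|\zeta_\PP(m')\|$. For complex $|s|\le1$, Gronwall's inequality gives $\|\zeta_\PP(e^{-s\zeta}m')\|\le C\|\zeta_\PP(m')\|$. Also $\|\dd\langle\Phi,\zeta\rangle\|\le C\|\zeta_\PP\|$. So, for $|s|\le1/\sigma_\zeta(m')$,
\begin{equation}\label{eqn:gronwall}
\dist\big(e^{-s\zeta}m',m'\big)\le\frac C{\sqrt k},\qquad k\,\big|\langle\Phi(e^{-s\zeta}m')-\Phi(m'),\zeta\rangle\big|\le C\,\sigma_\zeta(m').
\end{equation}

\begin{lem}\label{lem:domination}
Let $b_l(m')$ be the diagonal value at $m'\in M$ of the kernel of $\mathsf B$ on $R_l$, and let $\sigma:=\sigma_\beta(m')$. Then
$$b_l(m')\le\frac{C\,k^d}{\sigma}\,\exp\left(-c\,\sqrt k\,\big\|\Phi(m')|_{\mathfrak p}\big\|-\frac{c}{\sigma}\,\big|n-l\,\langle\Phi(m'),\beta\rangle\big|\right).$$
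\end{lem}

\begin{proof}
Write $g=e^{\eta/\sqrt k}\,t$, $t\in T$, in the first integral of (\ref{eqn:schur}). Theorem \ref{thm:decay} and (\ref{eqn:cos}) give
$$b_l(m')\le Ck^d\int_{\mathfrak p}e^{C|\eta|-c|\eta|^2}\,\dd\eta\int_Te^{-c\sqrt k\,\dist(t\,m',m')}\,\dd t.$$
Diagonalize $T$ on $V$, with weights $w_i$, and let $m'=[z]$ with $|z|=1$. Then
\begin{align*}
\sin^2\dist\big(e^{\vartheta\beta}m',m'\big)&=\sum_{i<j}|z_iz_j|^2\,\big|e^{\imath w_i\vartheta}-e^{\imath w_j\vartheta}\big|^2,\\
\|\beta_\PP(m')\|^2&\asymp\sum_{i<j}|z_iz_j|^2\,(w_i-w_j)^2.
\end{align*}
Keeping the pair $(i,j)$ that gives the largest term of the second sum, we see that the integral over $T$ is at most $C/\sigma$. Thus $b_l\le Ck^d/\sigma_\beta$ on all of $M$.

Being a sum of squared norms of highest weight vectors, $b_l$ satisfies (\ref{eqn:tilt}). Apply this once with $\xi=\pm\imath\beta/\sigma$, and once with $\xi\in\mathfrak n$ of norm $k^{-1/2}$. In both cases $m'$ moves by $O(k^{-1/2})$, so $\sigma_\beta$ changes by a bounded factor, and the integrand in (\ref{eqn:tilt}) is constant up to $O(1)$; in the first case this is (\ref{eqn:gronwall}). Choose the sign, or the phase, of $\xi$ so as to maximize the exponent. This improves the bound $Ck^d/\sigma$ at $m'$ by either of the two exponential factors in the statement. Now take the geometric mean.
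\end{proof}

For $y\in X$ let $e_{l,y}:=k^{-d/2}\,\Pi_l(\cdot,y)$. These vectors are bounded, and $\mu(g)\,e_{l,y}=e_{l,gy}$. Let $x_1,x_2$ be as in Theorem \ref{thm:near}, but with no assumption on $G_x$ for the moment. Set $y_j:=e^{-\eta/\sqrt k}x_j$. By (\ref{eqn:schur}),
\begin{equation}\label{eqn:sum}
k^{-d}\,\Pi_{\bnu}(x_1,x_2)=\nu\int_{G/T}\sum_lI_l(\eta)\,\dd(gT),\qquad I_l(\eta):=\big\langle\mathsf B\,e_{l,y_2},e_{l,y_1}\big\rangle.
\end{equation}
We have $2|I_l(\eta)|\le k^{-d}\big(b_l(m_{y_1})+b_l(m_{y_2})\big)$. Lemma \ref{lem:domination} now yields two bounds, which will justify passing to the limit in (\ref{eqn:sum}).

Up to $O(k^{-1/2})$, $\Phi(m_{y_j})$ is obtained by rotating $\Phi(m)$ through the angle $2|w|/\sqrt k$. Fix $c_0>0$ with $c_0\,l\le n/2$ for all the levels considered. If $\langle\Phi(m_{y_j}),\beta\rangle<c_0$, then $b_l(m_{y_j})\le Ce^{-c\sqrt k}$. Otherwise the angle is at most $\pi/2$, so $\sqrt k\,\|\Phi(m_{y_j})|_{\mathfrak p}\|\ge c|\eta|-C$, and the remaining factors in Lemma \ref{lem:domination} sum over $l$ to $O(k^d)$. Hence
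\begin{equation}\label{eqn:dom1}
\sum_l|I_l(\eta)|\le C\,e^{-c|\eta|}.
\end{equation}
Next, set $\sigma_0:=1$ if $\beta_\PP(m)=0$, and $\sigma_0:=\sqrt k$ otherwise. For $\eta$ in a compact set we have $\sigma_\beta(m_{y_j})\asymp\sigma_0$ and $k\,|\langle\Phi(m_{y_j}),\beta\rangle-2\lambda|\le C\sigma_0$. On such a set, therefore,
\begin{equation}\label{eqn:dom2}
|I_l(\eta)|\le C\,\sigma_0^{-1}\,e^{-c\,|n-2\lambda l|/\sigma_0}.
\end{equation}

\subsubsection{The limit representation}

Consider a sequence $\nu\to+\infty$, with $x_1,x_2$ depending on $\nu$. It suffices to prove the two Theorems along a subsequence of any such sequence.

The stabilizer $G_m$ of $m$ fixes $\Phi(m)$, so it lies in $T$. Define a character $\gamma$ of $G_m$ by $t^{-1}x=\gamma(t)\,x$; its kernel is $G_x$. On $R_l$ consider the unitary operators
$$U_l(\xi):=e^{-\imath\,l\,\langle\Phi(m),\xi\rangle/\sqrt k}\,\mu\big(e^{\xi/\sqrt k}\big)\quad(\xi\in\mathfrak g),\qquad u_l(t):=\gamma(t)^{-l}\,\mu(t)\quad(t\in G_m).$$
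The connection form is $\dd\theta+\Im\,\partial\varphi$. It is $G$-invariant, and takes the value $-\langle\Phi,\xi\rangle$ on the vector field of $\xi$. Hence a finite product of these operators, with bounded arguments, sends $e_{l,x_j}$ to a vector $e^{\imath l\theta}\,e_{l,x+z}$, where $\theta=O(1/k)$ and $z=O(k^{-1/2})$ do not depend on $l$. By Lemma \ref{lem:symbol}, the inner products of such vectors change by $o(1)$ when the level $k$ is replaced by $l=k+O(\sqrt k)$.

At level $k$, for $y=x+z$ with $z=O(k^{-1/2})$ and for unit $\zeta\in\mathfrak g$, we claim that
\begin{equation}\label{eqn:generator}
\big\|\big(\dd\mu(\zeta)-\imath\,k\,\langle\Phi(m),\zeta\rangle\big)\,e_{k,y}\big\|\le C\,\sigma_\zeta(m).
\end{equation}
Indeed, $\sigma_\zeta(m_y)\asymp\sigma_\zeta(m)$ and $k\,|\langle\Phi(m_y)-\Phi(m),\zeta\rangle|\le C\sigma_\zeta(m)$. Let $f\in R_k$. By (\ref{eqn:mean}), (\ref{eqn:KN}) and (\ref{eqn:gronwall}), the holomorphic function $s\mapsto e^{-\imath ks\langle\Phi(m),\zeta\rangle}f(e^{-s\zeta}y)$ is at most $Ck^{d/2}\|f\|$ for $|s|\le1/\sigma_\zeta(m_y)$. Cauchy's inequality at $s=0$ gives (\ref{eqn:generator}).

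By (\ref{eqn:generator}), the vectors $U_k(\xi)\,u_k(t)\,e_{k,x_j}$ are locally equicontinuous functions of $(\xi,t)$. Also, $\mu(e^{\zeta/k})$ acts on them as the scalar $e^{\imath\langle\Phi(m),\zeta\rangle}$, up to $O(k^{-1/2})$. Along a subsequence their inner products converge locally uniformly. The limit is a positive definite kernel, which defines a Hilbert space containing vectors $e_1,e_2$ corresponding to $e_{k,x_1},e_{k,x_2}$. By the Campbell--Hausdorff formula, this space carries strongly continuous families of unitary operators $U(\xi)$ and $u(t)$, where $u$ is a representation of $G_m$ and
$$U(\xi)\,U(\xi')=e^{\frac\imath2\langle\Phi(m),[\xi,\xi']\rangle}\,U(\xi+\xi'),\qquad u(t)\,U(\xi)\,u(t)^{-1}=U(\Ad_t\xi).$$
For $l=k+O(\sqrt k)$, the matrix coefficients of products of $U_l$ and $u_l$ between the $e_{l,x_j}$ converge locally uniformly to those of $U$ and $u$ between the $e_j$.

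Since $[A(w),A(w')]=-2\,\Im(w\overline{w'})\,\beta$, the operators $\mathcal D(\alpha):=U(A(w))$, with $\alpha:=\sqrt{2\lambda}\,\overline w$, satisfy the Weyl relations $\mathcal D(\alpha)\mathcal D(\alpha')=e^{\imath\Im(\alpha\overline{\alpha'})}\mathcal D(\alpha+\alpha')$. By the Stone--von Neumann theorem they form a multiple of the Fock representation. Let $\mathcal N$ be its number operator, and $P_0$ the projector onto $\ker\mathcal N$. Note that $\dd\eta=\dd^2\alpha/\pi$. We use two standard identities, valid in the weak sense:
\begin{gather}
\mathsf q^{\mathcal N}=\frac1{1-\mathsf q}\int e^{-\frac{1+\mathsf q}{1-\mathsf q}\frac{|\alpha|^2}2}\,\mathcal D(\alpha)\,\frac{\dd^2\alpha}\pi\qquad(|\mathsf q|<1),\label{eqn:mehler}\\
\int\mathcal D(\alpha)\,P_0\,\mathcal D\big(e^{-2\imath\vartheta}\alpha\big)^*\,\frac{\dd^2\alpha}\pi=e^{2\imath\vartheta\mathcal N}.\label{eqn:coherent}
\end{gather}
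The first is Mehler's formula, and for $\mathsf q=0$ it reads $P_0=\int e^{-\lambda|w|^2}\,U(\eta)\,\dd\eta$. The second follows from the resolution of the identity by coherent states.

\subsubsection{Summation over the levels}

Set $e_j(\eta):=U(\eta)^*e_j$. Pass to a subsequence along which $n$ is constant modulo $|G_x|$, and also modulo $|G_m|$ if $G_m$ is finite. We claim that, for each $\eta\in\mathfrak p$,
\begin{equation}\label{eqn:levels}
\sum_lI_l(\eta)\longrightarrow\frac1{2\lambda}\sum_{t\in G_x}\overline{t_{11}}^{\,n}\,\big\langle P_0\,u(t)\,e_2(\eta),e_1(\eta)\big\rangle.
\end{equation}
To see this, insert (\ref{eqn:schur}) in $I_l(\eta)$, and write $g=e^{\zeta/\sqrt k}\,t$ with $\zeta\in\mathfrak p$ and $t\in T$. By Theorem \ref{thm:decay} and (\ref{eqn:cos}), the integrand is at most $C\exp\big(C|\zeta|-c|\zeta|^2-c\sqrt k\,\dist(t,G_m)\big)$. So dominated convergence applies in both of the following cases, and the integral in $\zeta$ produces $P_0$.

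\textbf{Case 1: $G_m=T$.} Here $\gamma(e^{\vartheta\beta})=e^{2\imath\lambda\vartheta}$, so $2\lambda$ is an integer, equal to $|G_x|$. Let $P^{(j)}$ be the projector onto the subspace where $u(e^{\vartheta\beta})=e^{\imath j\vartheta}$. If $j=n-2\lambda l$ is kept fixed, then
$$I_l(\eta)\to\big\langle P_0\,P^{(j)}e_2(\eta),e_1(\eta)\big\rangle.$$
By (\ref{eqn:dom2}) we may sum over all $j\equiv n\pmod{2\lambda}$. The sum of the corresponding $P^{(j)}$ is $(2\lambda)^{-1}\sum_{t\in G_x}\overline{t_{11}}^{\,n}u(t)$. This gives (\ref{eqn:levels}).

\textbf{Case 2: $G_m$ is finite.} Near each $t\in G_m$, parametrize $T$ by $e^{\vartheta\beta/\sqrt k}\,t$. Set $s_l:=(n-2\lambda l)/\sqrt k$. Uniformly for bounded $s_l$, we obtain
$$\sqrt k\,I_l(\eta)=\sum_{t\in G_m}\overline{t_{11}}^{\,n}\,\gamma(t)^l\,\phi_t(s_l)+o(1),$$
where
$$\phi_t(s):=\frac1{2\pi}\int_{\mathbb R}e^{-\imath s\vartheta}\,\big\langle P_0\,U(\vartheta\beta)\,u(t)\,e_2(\eta),e_1(\eta)\big\rangle\,\dd\vartheta.$$
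The last integrand is continuous and decays exponentially in $\vartheta$. The $s_l$ form a progression of step $2\lambda/\sqrt k$. Averaging over $|G_m|$ consecutive values of $l$ removes the terms with $\gamma(t)\ne1$. By (\ref{eqn:dom2}), the function $\phi:=\sum_{t\in G_x}\overline{t_{11}}^{\,n}\phi_t$ is therefore integrable, and the Riemann sums $\sum_lI_l(\eta)$ converge to $(2\lambda)^{-1}\int\phi(s)\,\dd s$. Fourier inversion gives (\ref{eqn:levels}).

\medskip
Combining (\ref{eqn:sum}), (\ref{eqn:dom1}) and (\ref{eqn:levels}), we may now integrate in $\eta$. For $t=e^{\vartheta\beta}$ we have $u(t)\,U(\eta)^*=U(\Ad_t\eta)^*\,u(t)$, and $\Ad_t$ multiplies $\alpha$ by $e^{-2\imath\vartheta}$. By (\ref{eqn:coherent}),
\begin{equation}\label{eqn:final}
k^{-d}\,\Pi_{\bnu}(x_1,x_2)\longrightarrow\frac1{2\lambda}\sum_{t=e^{\vartheta\beta}\in G_x}e^{-\imath n\vartheta}\,\big\langle e^{2\imath\vartheta\mathcal N}\,u(t)\,e_2,e_1\big\rangle.
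\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:near}]
If $t=\pm I$, then $e^{2\imath\vartheta\mathcal N}=1$, and $\langle u(t)\,e_2,e_1\rangle$ is the limit of $k^{-d}\,\Pi_k(t\,x_1,x_2)$. So the statement is (\ref{eqn:final}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagonal}]
Take $x_1=x_2=x$, so that $e_1=e_2=:e$ and $u(t)\,e=e$. Let $\eta\in\mathfrak p$. The curve $s\mapsto e^{-s\eta}x$ is horizontal, because $\langle\Phi,\eta\rangle$ is constant along it and vanishes at $m$. By (\ref{eqn:HLC}), its coordinates satisfy $z=-s\,\eta_\PP(m)+O(s^2)$ and $\theta=O(s^3)$. Lemma \ref{lem:peak} then gives
$$\langle U(\eta)\,e,e\rangle=\mathsf m^{-1}\,\pi^{-d}\,e^{-\|\eta_\PP(m)\|_\omega^2/2}.$$
As a quadratic form in $\alpha$, $\|\eta_\PP(m)\|_\omega^2$ has eigenvalues $c_1,c_2$. Evaluating the Gaussian integral in (\ref{eqn:mehler}), we obtain
$$\big\langle\mathsf q^{\mathcal N}e,e\big\rangle=\frac{1}{\mathsf m\,\pi^d}\cdot\frac2{\prod_{j=1}^2\sqrt{1+c_j+(1-c_j)\,\mathsf q}}\qquad(|\mathsf q|<1).$$
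The radicands have positive real part for $|\mathsf q|\le1$, so the identity extends by continuity to $\mathsf q=e^{2\imath\vartheta}$. Insert this in (\ref{eqn:final}), and recall that $k\sim\nu/(2\lambda)$.
\end{proof}

\begin{thebibliography}{CMM}

\bibitem[AK]{ak} V. Alexeev, A. Knutson, {\em Complete moduli spaces of branchvarieties}, J. Reine Angew. Math. \textbf{639} (2010), 39--71

\bibitem[A1]{a1} W. Arveson, {\em The Dirac operator of a commuting $d$-tuple}, J. Funct. Anal. \textbf{189} (2002), 53--79

\bibitem[A2]{a2} W. Arveson, {\em $p$-Summable commutators in dimension $d$}, J. Operator Theory \textbf{54} (2005), 101--117

\bibitem[BS]{bs} L. Boutet de Monvel, J. Sj\"ostrand, {\em Sur la singularit\'e des noyaux de Bergman et de Szeg\"o}, Ast\'erisque \textbf{34--35} (1976), 123--164

\bibitem[CMM]{cmm} D. Coman, X. Ma, G. Marinescu, {\em Equidistribution for sequences of line bundles on normal K\"ahler spaces}, Geom. Topol. \textbf{21} (2017), 923--962

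\bibitem[DLM]{dlm} X. Dai, K. Liu, X. Ma, {\em On the asymptotic expansion of Bergman kernel}, J. Differential Geom. \textbf{72} (2006), 1--41

\bibitem[De]{de} J.-P. Demailly, {\em Complex analytic and differential geometry}, Institut Fourier, Grenoble, 2012

\bibitem[DMS]{dms} S. Demko, W. F. Moss, P. W. Smith, {\em Decay rates for inverses of band matrices}, Math. Comp. \textbf{43} (1984), 491--499

\bibitem[Dy]{dy} A. Douady, {\em Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier \textbf{16} (1966), 1--95

\bibitem[Dg]{dg} R. G. Douglas, {\em A new kind of index theorem}, in: Analysis, geometry and topology of elliptic operators, 369--382, World Scientific, 2006

\bibitem[DTY]{dty} R. G. Douglas, X. Tang, G. Yu, {\em An analytic Grothendieck Riemann Roch theorem}, Adv. Math. \textbf{294} (2016), 307--331

\bibitem[E]{ei} D. Eisenbud, {\em The geometry of syzygies}, Graduate Texts in Mathematics \textbf{229}, Springer, 2005

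\bibitem[EE]{ee} M. Engli\v{s}, J. Eschmeier, {\em Geometric Arveson--Douglas conjecture}, Adv. Math. \textbf{274} (2015), 606--630

\bibitem[F1]{f1} S. Finski, {\em Semiclassical Ohsawa--Takegoshi extension theorem and asymptotics of the orthogonal Bergman kernel}, J. Differential Geom. \textbf{128} (2024)

\bibitem[F2]{f2} S. Finski, {\em On the localization of the Bergman kernel and applications to Toeplitz theory}, arXiv:2508.03416

\bibitem[FW]{fw} C. Franks, M. Walter, {\em Minimal length in an orbit closure as a semiclassical limit}, arXiv:2004.14872

\bibitem[G]{ga} A. Galasso, {\em Scaling limits for equivariant Szeg\H{o} kernels near a singular point of the moment map and applications to K\"ahler reduction}, arXiv:2611.30311

\bibitem[GP]{gp} A. Galasso, R. Paoletti, {\em Equivariant asymptotics of Szeg\"o kernels under Hamiltonian $SU(2)$-actions}, arXiv:1805.00637

\bibitem[GW]{gw} K. Guo, K. Wang, {\em Essentially normal Hilbert modules and $K$-homology}, Math. Ann. \textbf{340} (2008), 907--934

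\bibitem[H]{ho} L. H\"ormander, {\em An introduction to complex analysis in several variables}, third edition, North-Holland, 1990

\bibitem[HL]{hl} D. Huybrechts, M. Lehn, {\em The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010

\bibitem[J]{jo} J.-P. Jouanolou, {\em Th\'eor\`emes de Bertini et applications}, Progress in Mathematics \textbf{42}, Birkh\"auser, 1983

\bibitem[KS]{ks} M. Kennedy, O. M. Shalit, {\em Essential normality and the decomposability of algebraic varieties}, New York J. Math. \textbf{18} (2012), 877--890

\bibitem[MM]{mm} X. Ma, G. Marinescu, {\em Exponential estimate for the asymptotics of Bergman kernels}, Math. Ann. \textbf{362} (2015), 1327--1347

\bibitem[P1]{p1} R. Paoletti, {\em Asymptotics of Szeg\"o kernels under Hamiltonian torus actions}, Israel J. Math. \textbf{191} (2012), 363--403

\bibitem[P2]{p2} R. Paoletti, {\em Szeg\"o kernel equivariant asymptotics under Hamiltonian Lie group actions}, arXiv:2104.01801

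\bibitem[Sh]{sh} O. M. Shalit, {\em Stable polynomial division and essential normality of graded Hilbert modules}, J. London Math. Soc. \textbf{83} (2011), 273--289

\bibitem[SZ]{sz} B. Shiffman, S. Zelditch, {\em Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds}, J. Reine Angew. Math. \textbf{544} (2002), 181--222

\bibitem[Sk]{sk} H. Skoda, {\em Prolongement des courants, positifs, ferm\'es de masse finie}, Invent. Math. \textbf{66} (1982), 361--376

\bibitem[Z]{z} S. Zelditch, {\em Szeg\"o kernels and a theorem of Tian}, Int. Math. Res. Not. \textbf{6} (1998), 317--331

\end{thebibliography}
\end{document}
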